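\documentclass[a4paper,10pt]{amsart}
\usepackage[top=80pt,bottom=65pt,left=70pt,right=70pt]{geometry}
\usepackage{amsthm,amsmath,amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareSymbolFont{cyr}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyr}{"58}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bu}{\mathbf{u}}
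\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Lie}{\mathrm{Lie}}
\newcommand{\Ta}{\mathrm{Ta}}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\et}{\mathrm{et}}
\newcommand{\zmod}[1]{\Z/{#1}\Z}
\newcommand{\br}[1]{\langle #1\rangle}

\begin{document}

\title{Shafarevich--Tate groups of Eisenstein quotients at the prime 2}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $N\equiv 1 \pmod 8$ be a prime, and let $\m$ be the Eisenstein maximal ideal of level $N$ and residue characteristic $2$. We show that the Shafarevich--Tate group of $J_0(N)$, and of each of its optimal quotients, has trivial $\m$-primary part. This is the case excluded from Mazur's vanishing theorem. We also prove the $\m$-part of the Birch and Swinnerton-Dyer formula for every quadratic twist of these quotients that has odd discriminant and analytic rank zero.
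\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Let $N$ be a prime and let $J$ be the Jacobian of $X:=X_0(N)$. Write $\T$ for its Hecke ring and $I\subset \T$ for the Eisenstein ideal. The ring $\T/I$ is cyclic of order $n$, the numerator of $\frac{N-1}{12}$, so each prime $p$ dividing $n$ gives an Eisenstein maximal ideal $(p,I)$.

By descent at these ideals, Mazur \cite{M77} proved that the Eisenstein quotient of $J$ has finitely many rational points. For odd $p$ he proved moreover that the $(p,I)$-primary part of $\Sha(J/\Q)$ is zero \cite[III.3.6]{M77}. That argument uses the splitting of the Eisenstein kernel into its cuspidal and Shimura subgroups, which fails for $p=2$. The value of $\Sha$ is predicted, at $2$ as elsewhere, by the following.

\begin{conj}[Birch and Swinnerton-Dyer]\label{conj}
Let $B$ be an abelian variety over $\Q$ with $L(B,1)\neq 0$, real period $\Omega_B$ and component groups $\Phi_v(B)$. Then
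$$
\frac{L(B,1)}{\Omega_B}=\frac{\#\Sha(B/\Q)\prod_v \#\Phi_v(B)(\F_v)}{\#B(\Q)\cdot\#B^\vee(\Q)}.
$$
\end{conj}

This paper treats the Eisenstein prime $2$. Thus we suppose throughout that $N\equiv 1\pmod 8$, which means that $n$ is even, and we put $\m:=(2,I)$. An \emph{optimal quotient} is an abelian variety $A=J/\fa J$, where $\fa$ is an ideal with $\T/\fa$ torsion-free. The case $A=J$ is allowed. Let $C_A$ be the image in $A$ of the $2$-primary part of the cuspidal group. A subscript $\m$ denotes tensor product with the completion $\T_\m$.

\begin{thm}\label{thm:sha}
Let $A$ be an optimal quotient of $J$. Let $K$ be $\Q$, or an imaginary quadratic field of odd class number other than $\Q(i)$. Then $\Sha(A/K)_\m=0$. Moreover:
\begin{itemize}
\item if $K$ has one place above $N$, then $A(K)_\m=C_A$;
\item if $K$ has two places above $N$, then $A(K)_\m$ is the direct sum of $C_A$ and a free $(\T/\fa)_\m$-module of rank one generated by the Heegner point.
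\end{itemize}
\end{thm}

Now let $B=A^\chi$ be the twist of $A$ by a character $\chi$ with $\chi^2=1$, and suppose that $L(B,1)\neq0$. The groups on the right side of Conjecture \ref{conj} are $\T$-modules, so their orders factor over the maximal ideals of $\T$. The left side factors as well (cf.\ \cite{AS05}). Indeed, let $\cL(\chi)\in\T\otimes\R$ act on each newform $f$ by $L(f\otimes\chi,1)$, and let $\Lie(B)$ be the Lie algebra over $\Z$ of the N\'eron model. Then $H_1(B(\C),\Z)^+$ and $\cL(\chi)\Lie(B)$ are commensurable $\T$-stable lattices in $\Lie(B)\otimes\R$, and
$$
\frac{|L(B,1)|}{\Omega_B}=\frac{[H_1(B(\C),\Z)^+:\cL(\chi)\Lie(B)]}{\#\pi_0(B(\R))}.
$$
We define $(L(B,1)/\Omega_B)_\m$ by completing the three modules on the right at $\m$.

\begin{thm}\label{thm:bsd}
Let $A$ be an optimal quotient of $J$, let $\chi$ be trivial or quadratic of odd conductor, and let $B=A^\chi$. If $L(B,1)\neq 0$, then
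\begin{equation}\label{eq:bsd}
\left(\frac{L(B,1)}{\Omega_B}\right)_{\!\m}=\frac{\#\Sha(B/\Q)_\m\prod_v \#\Phi_v(B)(\F_v)_\m}{\#B(\Q)_\m\cdot\#B^\vee(\Q)_\m}.
\end{equation}
\end{thm}

There is no condition on the dimension of $A$, on the sign of $\chi$, on the odd primes dividing its conductor, or on the size of $\Sha(B/\Q)_\m$.

For odd Eisenstein primes, quadratic twists and Heegner points were studied by Mazur \cite{M79} and Gross \cite{Gr84}. At $2$, the results known to us concern elliptic curves or individual examples. Stein and Watkins \cite{SW04} treated the Neumann--Setzer curves. Cai, Li and Zhai \cite{CLZ20} proved the $2$-part of Conjecture \ref{conj} for twists of certain elliptic curves by products of primes subject to splitting conditions. A recent preprint \cite{OAI26} gives a $2$-converse theorem for elliptic curves with a rational point of order $2$. Keller and Stoll \cite{KS25} verified the full formula for many individual modular abelian surfaces. We claim no novelty in dimension one.

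The proof of Theorem \ref{thm:sha} is a descent along a generator of $I\T_\m$. The unit $-1$, which could contribute to the Selmer group, disappears because it is exactly the class of the non-split Eisenstein kernel. The same non-splitting makes the Tate module cohomologically trivial at the real place, and this allows us to use Kato's zeta elements \cite{Ka04} with no loss of powers of $2$. We then pass from one twist to another by a congruence. This way of using congruences goes back to Greenberg and Vatsal \cite{GV00} and, for zeta elements, to Kim, Lee and Ponsinet \cite{KLP}. Wuthrich \cite{Wu14} used the vanishing of classical $\mu$-invariants to make Kato's bound integral at odd reducible primes.

In \S\ref{sec:ideal} we recall what we need from \cite{M77}. The Eisenstein kernel of an optimal quotient is described in \S\ref{sec:structure}, and Theorem \ref{thm:sha} follows in \S\ref{sec:descent}. We compute periods in \S\ref{sec:periods} and compare zeta elements in \S\ref{sec:zeta}. The proof of Theorem \ref{thm:bsd} is completed in \S\ref{sec:bsd}.

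\subsection{Notation}
Put $R:=\T_\m$ and $H:=H_1(X(\C),\Z)$. We identify $V:=H_\m$ with the $\m$-adic Tate module of $J$. Complex conjugation is denoted by $c$, and $H^\pm$ are its eigenlattices. The intersection pairing $\br{\ ,\ }$ on $H$ is perfect and alternating. The elements of $\T$ are self-adjoint for it, and $\br{cy,cy'}=-\br{y,y'}$.

For an optimal quotient $A=J/\fa J$ we put $\cO:=(\T/\fa)_\m$. Both theorems are trivial if $\cO=0$, so we assume that $\cO\neq0$. Then $\cO$ is a local order in a product of $2$-adic fields. For commensurable lattices, $[M:M']$ is the generalized index, and $\|a\|:=[\cO:a\cO]$ for $a\in(\cO\otimes\Q)^\times$.

\section{The Eisenstein ideal at $2$}\label{sec:ideal}
Call a prime $\ell$ \emph{good} if $\ell\equiv 3\pmod 4$ and $\ell$ is not a square modulo $N$.

\begin{thm}[Mazur]\label{thm:mazur}
The following hold.
\begin{enumerate}
\item We have $\T/I\simeq\zmod n$, and $1+\ell-T_\ell$ generates $IR$ for every good prime $\ell$.
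\item The $R$-module $V$ is free of rank two.
\item The torsion subgroup of $J(\Q)$ is cyclic of order $n$, generated by $(0)-(\infty)$. It is killed by $I$ and maps isomorphically onto $\Phi_N(J)$.
\item The maximal \'etale subcover of $X_1(N)\to X$ defines a closed subgroup scheme $\Sigma\simeq\mu_n$ of $J$ over $\Z[1/N]$, which is killed by $I$.
\end{enumerate}
\end{thm}
\begin{proof}
In \cite{M77}, see II.9.7 and II.18.10 for (1), II.16.3 for (2), II.11.1, III.1.2 and the appendix for (3), and II.11.6--7 for (4).
\end{proof}

We fix a good prime $\ell$ and put $\eta:=1+\ell-T_\ell$. By the Weil bound, $\eta$ is an isogeny. Define $t\geq s\geq1$ by
$$
R/\eta R\simeq\zmod{2^t}\quad\text{and}\quad \cO/\eta\cO\simeq\zmod{2^s}.
$$
The lattice $H_1(A(\C),\Z)$ is the torsion-free quotient of $H/\fa H$. Since $V$ is free, the $\m$-adic Tate module of $A$ is $V_A=V\otimes_R\cO$.

\section{The structure of $A[\eta]_\m$}\label{sec:structure}
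Let $G_A:=A[\eta]_\m\simeq V_A/\eta V_A$. The Galois module $J[I]$ was determined by Csirik \cite{Cs02}, and the torsion and component groups of optimal quotients by Emerton \cite{Em03}. We give a direct proof of the form of their results that we use.

\begin{thm}\label{thm:structure}
Let $A$ be an optimal quotient.
\begin{enumerate}
\item There is an exact sequence of Galois modules
\begin{equation}\label{eq:ext}
0\to\mu_{2^s}\to G_A\to\zmod{2^s}\to0
\end{equation}
whose connecting map sends $1$ to $-1\in \Q^\times/(\Q^\times)^{2^s}$.
\item The $2$-divisible group $A[\m^\infty]$ is ordinary over $\Z_2$. Its connected and \'etale parts have Tate modules $V^0\otimes_R\cO$ and $V^\et\otimes_R\cO$, where $V^0$ and $V^\et$ are free of rank one over $R$. Over $\Q_2$, \eqref{eq:ext} is the generic fiber of the connected-\'etale sequence.
\item The group $C_A$ has order $2^s$ and maps isomorphically onto $\Phi_N(A)_\m$.
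\item If $K$ is $\Q$ or an imaginary quadratic field other than $\Q(i)$, then $A(K)[\m^\infty]=C_A$.
\end{enumerate}
\end{thm}

\begin{proof}
Write $G:=G_J$. It is a finite flat group scheme of order $4^t$ over $\Z[1/N]$.
\begin{itemize}
\item Step 1: The extension.

As $\T$ is self-adjoint, $G$ is its own Cartier dual. The closed immersion $\mu_{2^t}\to G$ given by $\Sigma$ therefore dualizes to a surjection $G\to\zmod{2^t}$. The composite vanishes, because over $\Z_2$ its source is connected and its target is \'etale. Comparing orders gives an exact sequence over $\Z[1/N]$
$$
0\to\mu_{2^t}\to G\to\zmod{2^t}\to0.
$$
Its generic fiber is a sequence of free $R/\eta R$-modules, and tensoring with $\cO$ gives \eqref{eq:ext}.

\item Step 2: The place $2$.

The kernels of the powers of $\eta$ exhaust $J[\m^\infty]$ and are successive extensions of $G$. Hence $J[\m^\infty]$ is ordinary. Let $V^0$ and $V^\et$ be the Tate modules of its connected and \'etale parts. Both are cyclic modulo $\eta$, hence cyclic over $R$. Their $\Z_2$-ranks add up to twice that of $R$, so both are free. The connected part of $V_A$ is the saturation of the image of $V^0$, and this image is already a direct summand. This proves (2).

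\item Step 3: $G$ is unramified at $N$.

The reduction of $J$ at $N$ is purely toric. Let $\tau$ generate the image of inertia on $V$. Then $V^\tau$ is the Tate module of the torus, and $\tau-1$ embeds $V/V^\tau$ in $V^\tau$ with finite index. So $V^\tau\otimes\Q$ is free of rank one over $R\otimes\Q$, and the subgroup $V^\tau/\eta V^\tau$ of $G$ has order $2^t$. It meets $C_J$ trivially, since $C_J$ injects into the component group. Therefore
$$
G=V^\tau/\eta V^\tau\oplus C_J,
$$
and inertia acts trivially on both summands.

\item Step 4: The extension class.

The fiber of $G$ above $1\in\zmod{2^t}$ is a $\mu_{2^t}$-torsor over $\Z[1/N]$. By Step 3, its class is $\pm1$. If the class were $1$, then $G(\Q)$ would contain $\zmod2\oplus\zmod{2^t}$, contrary to Theorem \ref{thm:mazur}(3). This proves (1).

It follows that for a number field $K$ not containing $i$, the group $G_A(K)$ has order $2\cdot 2^{s-1}=2^s$.

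\item Step 5: The component group.

By Grothendieck \cite[\S11]{SGA7}, $\Phi_N(A)_\m$ is the torsion subgroup of $V_A/(\tau-1)V_A$, functorially in $A$. Step 3 gives $(\tau-1)V\subseteq\eta V^\tau$. Both have index $2^t$ in $V^\tau$, so they are equal. Also $V^\tau/\eta V^\tau\simeq G/C_J$ is cyclic, so $V^\tau$ is free on one element $v_1$. If $(\tau-1)v_2=\eta v_1$, then $v_1,v_2$ is a basis of $V$.

Thus $\Phi_N(J)_\m\to\Phi_N(A)_\m$ is the surjection $R/\eta R\to\cO/\eta\cO$. So $C_A$ maps onto a group of order $2^s$. Since $C_A\subseteq G_A(\Q)$, we obtain (3).

\item Step 6: The torsion.

For $K$ as in (4), some good prime $\ell'$ splits completely in $K$. By the Eichler--Shimura relation, $1+\ell'-T_{\ell'}$ kills $A(K)[\m^\infty]$. This element generates $\eta R$, so $A(K)[\m^\infty]=G_A(K)=C_A$. \qedhere
\end{itemize}
\end{proof}

\section{Vanishing of $\Sha(A/K)_\m$}\label{sec:descent}
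Let $K$ be as in Theorem \ref{thm:sha}. By genus theory $N$ is unramified in $K$. Let $\Sel\subseteq H^1(K,G_A)$ be the $\m$-part of the Selmer group of the isogeny $\eta$, so that
\begin{equation}\label{eq:sel}
0\to (A(K)/\eta A(K))_\m\to\Sel\to\Sha(A/K)[\eta]_\m\to0
\end{equation}
is exact. Since $\eta$ kills $\Phi_N(A)_\m$, localization and reduction define a map
$$
\mathrm{sp}:\Sel\to\bigoplus_{v\mid N}(A(K_v)/\eta A(K_v))_\m\to\bigoplus_{v\mid N}\Phi_N(A)_\m.
$$

\begin{prop}\label{prop:injective}
The map $\mathrm{sp}$ is injective.
\end{prop}
\begin{proof}
Let $y$ be in the kernel. At a finite place $v\nmid 2$, the class $y$ comes from a point reducing to the identity component. Over the maximal unramified extension of $K_v$, such points form a $2$-divisible group. Hence $y$ is unramified at $v$. At $v\mid2$, the class $y$ comes from the flat cohomology of the finite flat model of $G_A$.

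By Theorem \ref{thm:structure}(2), the image of $y$ in $H^1(K,\zmod{2^s})$ is then unramified at all finite places. It is zero because $K$ has odd narrow class number. So $y$ is the image of some $a\in K^\times/(K^\times)^{2^s}$.

We claim that $2^s$ divides $v(a)$ for every finite $v$. Over any extension of $K$, the kernel of $H^1(\mu_{2^s})\to H^1(G_A)$ is generated by $-1$. For $v\nmid2$, the claim follows by passing to the maximal unramified extension of $K_v$. For $v\mid2$, the flat class giving $y$ has trivial image in the cohomology of $\zmod{2^s}$, as this can be checked on the generic fiber. It therefore comes from a local unit, and $a$ agrees with that unit up to sign. This proves the claim.

As the class number is odd, $a$ is represented by a unit of $K$. Since $K\neq\Q(i)$, we may take this unit to be $\pm1$. Both classes die in $H^1(K,G_A)$, so $y=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sha}]
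Suppose that some points of $A(K)$ generate the target of $\mathrm{sp}$. Then \eqref{eq:sel} and Proposition \ref{prop:injective} show that $\eta$ is injective on $\Sha(A/K)_\m$. Each element of this group is killed by a power of $\eta$, so the group is zero. By Nakayama's lemma the same points generate $A(K)_\m$. If there is one place above $N$, the points of $C_A$ suffice by Theorem \ref{thm:structure}(3), and we are done.

Now let $N=\fn\bar\fn$ split in $K$, and let $h$ be the class number. The Heegner point is the image $y_K\in A(K)$ of $\sum\big((E,E[\fn])-(\infty)\big)$, where $E$ runs over the $h$ elliptic curves with multiplication by the maximal order of $K$. These pairs define points of $X$ over the Hilbert class field, which is unramified at $N$, and they have ordinary reduction above $N$. The group $E[\fn]$ is connected at the places above $\fn$ and \'etale at those above $\bar\fn$.

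So at one of the two places all $h$ points reduce to the smooth locus of the component of $X_{\F_N}$ through $\infty$, and at the other to that of the component through $0$. Identify $\Phi_N(A)_\m$ with $\zmod{2^s}$ by means of $(0)-(\infty)$. Then $y_K$ maps to $(0,h)$, up to the order of the places, while $C_A$ maps onto the diagonal. Since $h$ is odd, these generate.

Thus $\Sha(A/K)_\m=0$, and $M:=A(K)_\m$ equals $\cO y_K+C_A$. We have $\#M/\eta M=4^s$ and $\#M[\eta]=2^s$. Hence the determinant of $\eta$ has the same $2$-adic valuation on $M\otimes\Q$ as on $\cO\otimes\Q$. The first module is a quotient of the second, and $\eta$ has positive valuation in every field factor of $\cO\otimes\Q$. Therefore the two are isomorphic, and $\cO y_K$ is free.
\end{proof}

\section{Modular symbols and periods}\label{sec:periods}
Define
$$
x:=\sum_{0<k<\ell/2}\{0,k/\ell\}\in H.
$$
Since $c\{0,k/\ell\}=\{0,(\ell-k)/\ell\}$, the formula for $T_\ell$ on modular symbols gives
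\begin{equation}\label{eq:winding}
\eta\{0,\infty\}=(1+c)x.
\end{equation}
The next lemma is a form of results of Mazur \cite[II.18]{M77} and Merel \cite{Me96}.

\begin{lem}\label{lem:free}
The elements $x$ and $cx$ form an $R$-basis of $V$. We have $\br{x,rx}=0$ for all $r\in R$, and $\theta:r\mapsto\br{x,rcx}$ is an $R$-basis of $\Hom(R,\Z_2)$.
\end{lem}
\begin{proof}
By Theorem \ref{thm:structure}(1), $V/\m V$ is the regular representation of $\Gal(\Q(i)/\Q)$ over $\F_2$. So $V$ is cyclic over the local ring $R[c]$, and it is free by comparison of ranks. The point of order two in $\Sigma$ corresponds to the character of $H$ sending $\{0,a/b\}$ to $\left(\frac bN\right)$, for $(a,b)=1$ and $N\nmid b$. This character is trivial on $\m H$ and on $(c-1)H$. Its value at $x$ is $\left(\frac \ell N\right)^{(\ell-1)/2}=-1$, so $x$ generates $V$ over $R[c]$.

Self-adjointness gives $\br{x,rx}=-\br{x,rx}$. The last assertion follows because the pairing is perfect.
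\end{proof}

We view $\Lie(J)\otimes\C$ as the dual of the space of cusp forms. Let $\partial$ be the functional $f\mapsto a_1(f)$.

\begin{lem}\label{lem:lie}
We have $\Lie(A)_\m=\cO\partial$ and $\Lie(A^\vee)_\m=R[\fa]\partial$. The $\Z_2$-dual of the latter is the free $\cO$-module generated by $r\partial\mapsto\theta(r)$.
\end{lem}
\begin{proof}
Since $X$ is smooth over $\Z_2$, the $q$-expansion principle and the duality between $\T$ and cusp forms give $\Lie(J)_\m=R\partial$. After unramified base change, the Lie algebra of an ordinary $2$-divisible group is obtained functorially by extension of scalars from the cocharacter lattice of its connected part. By Theorem \ref{thm:structure}(2) and its Cartier dual, $\Lie(J)_\m\to\Lie(A)_\m$ is surjective and $\Lie(A^\vee)_\m$ is saturated in $\Lie(J)_\m$. This gives the two equalities. The dual of $R[\fa]$ is the torsion-free quotient of $\Hom(R,\Z_2)\otimes_R\cO=\cO\theta$.
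\end{proof}

Let $\chi$ be as in Theorem \ref{thm:bsd}, with discriminant $d$ and sign $\pm$. By Birch's formula, $\sqrt d\,\cL(\chi)\partial$ equals $\sum_{a \bmod d}\chi(a)\{a/d,\infty\}$ up to sign, and it lies in $H^\pm\otimes\Q$. We may therefore define $\varepsilon_\chi\in R\otimes\Q$ by
\begin{equation}\label{eq:eps}
\sqrt d\,\cL(\chi)\partial=\varepsilon_\chi(1\pm c)x\quad\text{in }V\otimes\Q.
\end{equation}
Let $\chi_\ell$ be the character of $\Q(\sqrt{-\ell})$.

\begin{prop}\label{prop:period}
If $B=A^\chi$ and $L(B,1)\neq0$, then $(L(B,1)/\Omega_B)_\m=\|\varepsilon_\chi\|$. Both $\eta\varepsilon_1$ and $\varepsilon_{\chi_\ell}$ are units of $R$.
\end{prop}
\begin{proof}
By Lemma \ref{lem:free}, $H_1(B(\C),\Z)_\m$ is free over $\cO[c]$. Hence $\pi_0(B(\R))_\m=0$, and the real cycles of $B$ give the lattice $\cO(1\pm c)x$. As $\chi$ is unramified at $2$, Lemma \ref{lem:lie} gives $\Lie(B)_\m=\cO\sqrt d\,\partial$. This proves the first assertion.

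The assertion on $\varepsilon_1$ is \eqref{eq:winding}. For $\chi_\ell$, the sum in Birch's formula is $-(1-c)x'$, where $x'=\sum_{0<k<\ell/2}\chi_\ell(k)\{0,k/\ell\}$. Since $x'\equiv x\pmod{2H}$, the element $\varepsilon_{\chi_\ell}$ is a unit.
\end{proof}

\section{Congruences between zeta elements}\label{sec:zeta}
Fix $\chi$ as in Theorem \ref{thm:bsd}. Put $\chi_0:=1$ if $\chi$ is even, and $\chi_0:=\chi_\ell$ if $\chi$ is odd. Let $F$ be the field cut out by $\chi$ and $\chi_0$, and let $\Delta:=\Gal(F/\Q)$. Let $S$ be the set of primes dividing $2N\ell d$. Cohomology over a ring of $S$-integers means Galois cohomology with ramification restricted to $S$ and $\infty$. Let $\Q_\infty=\bigcup\Q_j$ be the cyclotomic $\Z_2$-extension of $\Q$, with group $\Gamma$ and topological generator $\gamma$.

In this section we also fix a field factor of $R\otimes\Q$. Let $\fo$ be its ring of integers, $\pi$ a uniformizer, $k$ the residue field, and $f$ the corresponding newform. Put $\Lambda:=\fo[[\Gamma]]$. For a character $\psi$ of $\Delta$, put
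$$
\bH^i(\psi):=\varprojlim_j H^i\big(\cO_{\Q_j}[1/S],\,V\otimes_R\fo(\psi)\big).
$$

\subsection{Results of Kato}
Let $\widetilde H:=H_1(X(\C),\{0,\infty\};\Z)$. The Galois module $\widetilde H\otimes\Z_2=H^1(Y_0(N)_{\overline\Q},\Z_2(1))$ sits in an exact sequence
\begin{equation}\label{eq:boundary}
0\to\Ta_2J\to\widetilde H\otimes\Z_2\to\Z_2\to0,
\end{equation}
and $\eta$ kills the last term. Let $\pr:\widetilde H\to H\otimes\Q$ be the Hecke-equivariant projection. Let $m$ be the product of the odd primes in $S$, and fix $b>1$ with $b\equiv1\pmod{12m}$. For a Dirichlet character $\rho$, let $\cL_S(\rho)\in\T\otimes\C$ act on each newform by its $\rho$-twisted $L$-value at $1$, with the Euler factors in $S$ removed.

\begin{thm}[Kato]\label{thm:kato1}
For each $\xi\in\widetilde H$ there are classes
$$
z_M(\xi)\in H^1(\Z[\zeta_M,1/S],\widetilde H\otimes\Z_2)\qquad(M=2^jm,\ j\geq2),
$$
compatible with corestriction, with the following property. The dual exponential of $\pr\,z_M(\xi)$ lies in $H^0(X,\Omega^1)\otimes\Q(\zeta_M)$. For every character $\rho$ modulo $M$, the differential $\omega=\sum_a\rho(a)\sigma_a\exp^*(\pr\,z_M(\xi))$ satisfies
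\begin{equation}\label{eq:reciprocity}
\int_y\omega=(b^2-b\bar\rho(b))^2\,\br{\pr\,\xi,\ \cL_S(\rho)y}\qquad\text{for }y\in H^{\rho(-1)}\otimes\C.
\end{equation}
\end{thm}
\begin{proof}
For a Manin symbol $\xi$, take the integral classes of \cite[\S8.1]{Ka04} on $Y_1(N)$ attached to the corresponding element of $\mathrm{SL}_2(\Z)$. Here the weight is $2$, $r=r'=1$, and both auxiliary integers are $b$. Push them forward to $Y_0(N)$. The assertions are then \cite[Proposition 8.12, Theorems 6.6 and 9.7]{Ka04}, which are valid for every prime. Manin symbols generate $\widetilde H$, so linear combinations give the general case.
\end{proof}

\begin{thm}[Kato, Rohrlich]\label{thm:kato2}
The module $\bH^1(\psi)[1/2]$ is free of rank one over $\Lambda[1/2]$, and $\bH^2(\psi)$ is $\Lambda$-torsion. There is an element $\mathbf k\in\bH^1(\psi)[1/2]$ with the following properties.
\begin{enumerate}
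\item Its dual exponential at a character $\rho$ of $\Gamma$ of finite order is $L_S(f,\psi\rho,1)$ times a fixed non-zero differential. This is non-zero for all but finitely many $\rho$.
\item For each height one prime $\fp\neq(\pi)$ of $\Lambda$, the length of $\bH^2(\psi)_\fp$ is at most that of $\bH^1(\psi)_\fp/\Lambda_\fp\mathbf k$.
\end{enumerate}
\end{thm}
\begin{proof}
Apply \cite[Theorems 12.4 and 12.5]{Ka04} and \cite{Ro84} to $f\otimes\psi$. The local correction term in Kato's inequality vanishes because this form has odd level. His statements concern the direct image sheaf on $\Z[1/2]$. By the localization sequence, inverting an odd prime of $S$ does not change $\bH^1[1/2]$, and it multiplies the characteristic ideal of $\bH^2[1/2]$ by the Euler factor at that prime. We multiply his element by the same factors.
\end{proof}

By (1), an element of $\bH^1(\psi)\otimes\mathrm{Frac}(\Lambda)$ is determined by its dual exponentials at almost all $\rho$. We use this below without further comment.

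Let $\bz_\psi$ be the image of the system $\pr\,z_M(x)$ in this space, divided by $(b^2-b\sigma_b)^2$. This divisor is a unit at both $(\pi)$ and $(\gamma-1)$. By Lemma \ref{lem:free} and \eqref{eq:reciprocity}, $\bz_\psi$ is a non-zero constant multiple of $\mathbf k$.

\subsection{Determinants}
Let $\mathcal A$ be one of the complete local $R$-algebras $\cO$, $\fo$, $\Lambda$, $\Lambda[\Delta]$ and $k[[\Gamma]]$. Let $M$ be a twist of $V\otimes_R\mathcal A$ by a continuous $\mathcal A^\times$-valued character unramified outside $S$ and $\infty$. Then $M$ is free of rank one over $\mathcal A[c]$, because this holds residually. So the real place contributes no cohomology in positive degrees, and $R\Gamma(\Z[1/S],M)$ is a perfect complex in degrees $0$ to $2$. Its formation commutes with base change (see \cite[Chapter 4]{Ne06}), and its Euler characteristic is $-1$ by Tate's formula.

Let $P(\psi)$ be the complex of this kind that computes $\bH^\bullet(\psi)$. The free $\Lambda$-module $\det^{-1}P(\psi)$ lies in $\bH^1(\psi)\otimes\mathrm{Frac}(\Lambda)$. Choose a basis $\delta_\psi$ of it and write
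$$
\bz_\psi=\bu_\psi\delta_\psi,\qquad \bu_\psi\in\mathrm{Frac}(\Lambda).
$$
Theorem \ref{thm:kato2}(2) says that $\bu_\psi$ has non-negative order at each height one prime other than $(\pi)$.

\begin{prop}\label{prop:congruence}
The elements $\bu_\chi$ and $\bu_{\chi_0}$ lie in $\Lambda$. One of them is a unit if and only if the other is.
\end{prop}
\begin{proof}
The reduction $\overline P$ of $P(\psi)$ modulo $\pi$ does not depend on $\psi$. Let $\kappa$ be the fraction field of $k[[\Gamma]]$.
\begin{itemize}
\item Step 1: $\overline P\otimes\kappa$ is a line in degree one.

Recall that $V/\m V$ is induced from $\Q(i)$. By Shapiro's lemma,
$$
H^i(\overline P)=k\otimes\varprojlim_j H^i(\Z[\zeta_{2^j},1/S],\mu_2).
$$
This is zero for $i=0$. The fields $\Q(\zeta_{2^j})$ have odd class number by Weber's theorem, and they have a bounded number of places above $S$. The Kummer sequence then shows that $H^2(\overline P)$ is finite. The Euler characteristic gives the claim.

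\item Step 2: Localization at $(\pi)$.

Let $\bH$ be the localization at $(\pi)\subset\Lambda$ of
$$
\varprojlim_j H^1(\cO_{F\Q_j}[1/S],V\otimes_R\fo).
$$
The ring $\Lambda_{(\pi)}[\Delta]$ is local with residue field $\kappa$. By Step 1, the corresponding localized complex is free of rank one in degree one. So $\bH$ has a basis $\beta$ over $\Lambda_{(\pi)}[\Delta]$. Its images $\beta_\psi$ are bases of the modules $\bH^1(\psi)_{(\pi)}$, and they all have the same reduction in $H^1(\overline P)\otimes\kappa$.

In the next two steps we find $g\in\Lambda_{(\pi)}[\Delta]$ such that
\begin{equation}\label{eq:common}
\bz_\chi=\chi(g)\beta_\chi\quad\text{and}\quad \bz_{\chi_0}=\chi_0(g)\beta_{\chi_0}.
\end{equation}

\item Step 3: The case of even $\chi$.

Corestrict the classes $z_M(x)$ to the real abelian fields $F\Q_j$. By Brumer's theorem on Leopoldt's conjecture \cite{Br67}, the only $\Z_2$-extension of such a field is the cyclotomic one. Hence $\gamma$ acts trivially on $H^1(\cO_{F\Q_j}[1/S],\Z_2)$. By \eqref{eq:boundary}, the system $(\gamma-1)z_M(x)$ then comes from the Iwasawa cohomology of $\Ta_2J$.

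Map it to $\bH$ and divide by $(\gamma-1)(b^2-b\sigma_b)^2$, which is a unit at $(\pi)$. The result is $g\beta$ for an element $g$ satisfying \eqref{eq:common}.

\item Step 4: The case of odd $\chi$.

The operator $\eta$ maps $\widetilde H$ into $H$. So the classes $\eta z_M(\{0,\infty\})$, divided by $(b^2-b\sigma_b)^2$, define an element $g'\beta$ of $\bH$. By \eqref{eq:winding}, these classes satisfy \eqref{eq:reciprocity} with $\xi=(1+c)x$. Now
$$
\br{(1+c)x,y}=0\ \text{ for }y\in H^+,\qquad \br{(1+c)x,y}=2\br{x,y}\ \text{ for }y\in H^-.
$$
Hence $\psi(g')=0$ for even $\psi$, and $\psi(g')\beta_\psi=2\bz_\psi$ for odd $\psi$. The first condition says that $(1+c)g'=0$, where $c$ now denotes complex conjugation in $\Delta$. As $c\neq1$, we can write $g'=(1-c)g$. This $g$ satisfies \eqref{eq:common}.

\item Step 5: Conclusion.

The elements $\beta_\psi$ and $\delta_\psi$ are bases of the same $\Lambda_{(\pi)}$-module. By \eqref{eq:common}, $\bu_\chi$ and $\bu_{\chi_0}$ are therefore integral at $(\pi)$. They are integral at all other height one primes, so they lie in $\Lambda$.

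Since $\chi(g)\equiv\chi_0(g)\pmod\pi$, the elements $\bz_\chi$ and $\bz_{\chi_0}$ have the same reduction. Both $\delta_\chi$ and $\delta_{\chi_0}$ reduce to bases of $\det^{-1}\overline P$ over $k[[\Gamma]]$. So the reductions of $\bu_\chi$ and $\bu_{\chi_0}$ differ by a unit of $k[[\Gamma]]$. \qedhere
\end{itemize}
\end{proof}

\section{The Birch and Swinnerton-Dyer formula at $\m$}\label{sec:bsd}
We keep the notation of \S\ref{sec:zeta}, but we let $\fo$ vary and write $\bu_{\psi,\fo}$ for $\bu_\psi$. Its value at the trivial character of $\Gamma$ is $\bu_{\psi,\fo}(1)$.

\begin{prop}\label{prop:index}
Let $\psi\in\{\chi,\chi_0\}$ and $B=A^\psi$, and suppose that $L(B,1)\neq0$. Then the quotient of the left side of \eqref{eq:bsd} by the right side is
$$
\prod_\fo\#\big(\fo/\bu_{\psi,\fo}(1)\fo\big),
$$
where the product is over the field factors of $\cO\otimes\Q$.
\end{prop}
\begin{proof}
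Let $T$ be the $\m$-adic Tate module of $B$, and put $H^i:=H^i(\Z[1/S],T)$. The groups $B(\Q)$ and $\Sha(B/\Q)_\m$ are finite by \cite[Corollary 14.3]{Ka04}. Let $H^1_{\mathrm s}$ be the quotient of $H^1(\Q_2,T)$ by the Kummer image. At an odd prime the Kummer image is all of the local cohomology, and at the real place the Tate cohomology vanishes. So Poitou--Tate duality gives an exact sequence
\begin{multline}\label{eq:PT}
0\to B(\Q)_\m\to H^1\to H^1_{\mathrm s}\to\Sha(B^\vee/\Q)_\m^*\to H^2\\
\to\bigoplus_{v\in S}B^\vee(\Q_v)[\m^\infty]^*\to B^\vee(\Q)_\m^*\to0,
\end{multline}
where $*$ denotes the Pontryagin dual. In particular $H^2$ is finite, and $H^1\otimes\Q$ is free of rank one over $\cO\otimes\Q$.

Let $z\in H^1\otimes\Q$ be the $\psi$-twisted corestriction of $\pr\,z_M(x)/(b^2-b)^2$. Write $z$ as $u$ times a basis of $\det_\cO^{-1}R\Gamma(\Z[1/S],T)$. By base change, the image of $u$ in each field factor is $\bu_{\psi,\fo}(1)$ up to a unit of $\fo$. Thus the product in the statement is $\|u\|=[H^1:\cO z]/\#H^2$, where the index includes the order of the torsion of $H^1$. By \eqref{eq:PT},
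\begin{equation}\label{eq:u}
\|u\|=\frac{[H^1_{\mathrm s}:\cO z]\cdot\#B(\Q)_\m\cdot\#B^\vee(\Q)_\m}{\#\Sha(B^\vee/\Q)_\m\prod_{v\in S}\#B^\vee(\Q_v)[\m^\infty]}.
\end{equation}

It remains to compute the local terms. The computation also shows that $z$ is non-zero in every factor, so that these indices are defined. Let $e_v\in(\T\otimes\Q)^\times$ be the reciprocal of the $\psi$-twisted Euler factor at $v$, evaluated at $1$. With $e_S:=\prod_{v\in S}e_v$ we have $\cL_S(\psi)=e_S\cL(\psi)$.

Let $d_\psi$ be the discriminant of $\psi$. Identify $H^\pm\otimes\C$ with $\Lie(J)\otimes\C$ and apply \eqref{eq:reciprocity} to $y=r\sqrt{d_\psi}\,\partial$, with $r\in\T$. By \eqref{eq:eps} and Lemma \ref{lem:free}, the functional $\exp^*z$ is the restriction to $\Lie(B^\vee)_\m$ of
$$
r\sqrt{d_\psi}\,\partial\longmapsto\br{x,\ re_S\varepsilon_\psi(1\pm c)x}=\pm\theta(re_S\varepsilon_\psi).
$$
By Lemma \ref{lem:lie}, $\cO\exp^*z$ therefore has index $\|e_S\varepsilon_\psi\|$ in the dual of $\Lie(B^\vee)_\m$.

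On the other hand, local duality identifies $\exp^*H^1_{\mathrm s}$ with the dual of the lattice $\log B^\vee(\Q_2)_\m$ \cite[\S3]{BK90}. Give $\Lie(B^\vee)_\m$ volume one. As the reduction at $2$ is good, the group $B^\vee(\Q_2)_\m$ has volume $\#B^\vee(\F_2)_\m/\|2\|=\|e_2\|$. The kernel of $\log$ is the torsion subgroup. Hence
$$
[H^1_{\mathrm s}:\cO z]=\|e_S\varepsilon_\psi\|\cdot\frac{\#B^\vee(\Q_2)[\m^\infty]}{\|e_2\|}.
$$
For odd $v$, counting points on the special fiber of the N\'eron model gives
$$
\#B^\vee(\Q_v)[\m^\infty]=\|e_v\|\cdot\#\Phi_v(B^\vee)(\F_v)_\m.
$$
When we substitute in \eqref{eq:u}, the factors $\|e_v\|$ cancel. The pairings of Cassels--Tate and Grothendieck are compatible with $\T$, so we may replace $B^\vee$ by $B$ in the orders of $\Sha$ and of the component groups. Proposition \ref{prop:period} now gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bsd}]
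By Propositions \ref{prop:congruence} and \ref{prop:index}, it is enough to show that $\bu_{\chi_0,\fo}$ is a unit for every field factor of $R\otimes\Q$.

Let $A_0$ be the optimal quotient defined by the kernel of $\T\to R$, and let $B_0:=A_0^{\chi_0}$. For this quotient we have $\cO=R$. Moreover $A_0$, $A_0^\vee$ and $J$ have the same $\m$-divisible group. By Proposition \ref{prop:period}, $L(B_0,1)\neq0$. We compare the two sides of \eqref{eq:bsd} for $B_0$, using Theorem \ref{thm:structure}.
\begin{itemize}
\item Suppose that $\chi_0=1$. The left side is $2^{-t}$. The two torsion groups and the component group at $N$ all have $\m$-part of order $2^t$. So the right side is at least $2^{-t}$.

\item Suppose that $\chi_0=\chi_\ell$. The left side is $1$. Both $B_0(\Q)_\m$ and $B_0^\vee(\Q)_\m$ consist of the anti-invariant elements of $J(\Q(\sqrt{-\ell}))[\m^\infty]=C_J$, so they have order $2$. The reduction at $\ell$ is purely additive, so the rational point of order $2$ is non-zero in $\Phi_\ell(B_0)$. The group $\Phi_N(B_0)_\m$ is cyclic of order $2^t$, so its point of order $2$ is defined over $\F_N$. Hence the right side is at least $1$.
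\end{itemize}
In both cases, Proposition \ref{prop:index} shows that the product of the positive integers $\#(\fo/\bu_{\chi_0,\fo}(1)\fo)$ is at most $1$. So each $\bu_{\chi_0,\fo}(1)$ is a unit of $\fo$, and each $\bu_{\chi_0,\fo}$ is a unit of $\Lambda$.
\end{proof}

\begin{rem}
The proof shows that $\bz_\chi$ is a basis of $\det^{-1}P(\chi)$, whether or not $L(f\otimes\chi,1)$ vanishes. This is Kato's main conjecture for $f\otimes\chi$ over $\Q_\infty$ in determinant form, including the height one prime above $2$.
\end{rem}

\begin{rem}
Our results say nothing about twists of even conductor, or about the other maximal ideals of $\T$ above $2$. Sometimes there are no such ideals. By Calegari and Emerton \cite{CE05}, $R$ has $\Z_2$-rank $2^{j-1}-1$, where $2^j$ exactly divides the class number of $\Q(\sqrt{-N})$. For $N=41$ this class number is $8$ and $X$ has genus $3$, so $\T\otimes\Z_2=R$. Thus Theorem \ref{thm:bsd} gives the whole $2$-part of Conjecture \ref{conj} for every quadratic twist of the threefold $J_0(41)$ with odd discriminant and analytic rank zero.
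\end{rem}

\end{document}
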